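\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Local statistics of the bead model\\ with arbitrary boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the bead model, points on parallel threads are uniformly distributed subject to interlacing. We prove that its local statistics are universal. In any domain and for any boundary condition, they converge to one of Boutillier's determinantal measures at every point where the limit shape is differentiable with a nondegenerate slope. This applies to Poissonized Young tableaux of general and skew shapes. We deduce that Boutillier's measures are the only nontrivial ergodic Gibbs measures, without any integrability assumption. They are also the only Gibbs measures with a nondegenerate asymptotic slope, without any invariance assumption.
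\end{abstract}

\section{Introduction and presentation of the results}

Place beads on the lines $\{k\}\times\RR$, $k\in\ZZ$, called \emph{threads}, according to two rules:
\begin{itemize}
\item a bounded set contains finitely many beads;
\item the beads of neighboring threads interlace.
\end{itemize}
Boutillier \cite{Bou} constructed a family of ergodic Gibbs measures on these configurations and showed that they are limits of periodic dimer models. We index them by a complex number $u$ with $\Im u>0$. The measure $\PP_u$ is determinantal, with kernel
\begin{equation}\label{eq:Ju}
J_u((k,s),(l,t))=\frac1{2\pi i}\int_{\bar u}^{u}z^{k-l}e^{z(t-s)}\,dz-\mathbf 1_{l>k,\,t>s}\frac{(t-s)^{l-k-1}}{(l-k-1)!},
\end{equation}
where the contour passes to the right of $0$. Up to a dilation of the threads and a conjugation, this is the kernel $J_\gamma$ of \cite{Bou} with $\gamma=\cos\arg u$. Our aim is to show that these measures describe the bulk of the model whatever the boundary condition.

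A \emph{height function} is a map $h:\ZZ\times\RR\to\ZZ$, nondecreasing and right-continuous in the second variable, such that $h(k-1,t)-h(k,t)\in\{0,1\}$. Its jumps are the beads. We think of $t$ as time, and say that the \emph{site} $k$, which lies between the threads $k-1$ and $k$, carries a particle when this difference is $1$. A bead $(k,t)$ is then a jump of a particle from site $k$ to site $k+1$. The plane associated with $u$ is
\[
\ell_u(k,t)=\frac{t\,\Im u-k\arg u}{\pi}.
\]
These planes have all the \emph{nondegenerate} slopes, those with a density of beads in $(0,\infty)$ and a density of particles in $(0,1)$.

Let $B_N=\{-N,\dots,N\}\times[-N,N]$, and let $\partial B_N$ be the part where $|k|=N$ or $|t|=N$. Given the values $\xi$ of $h$ on $\partial B_N$, the possible positions of the beads inside form a polytope. If it has positive volume, we call $\xi$ a \emph{boundary condition} and write $\PP_N^\xi$ for the uniform measure on it. A \emph{Gibbs measure} is a law on height functions modulo constants whose conditional law in every $B_N$, given the outside, is $\PP_N^\xi$.

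\begin{thm}\label{thm:main}
Let $\Im u>0$, let $\Lambda\subset\ZZ\times\RR$ be bounded, and let $\delta>0$. There are $\varepsilon>0$ and $N_0$ with the following property. If $N\ge N_0$ and the boundary condition $\xi$ satisfies $|\xi-\ell_u|\le\varepsilon N$ on $\partial B_N$, then the laws of the beads in $\Lambda$ under $\PP_N^\xi$ and under $\PP_u$ are within $\delta$ in total variation.
\end{thm}

No regularity of $\xi$ is required, so the theorem applies inside any domain.

\begin{cor}\label{cor:shape}
Let $h_N$ be random height functions which, given the outside, are uniform in a fixed macroscopic neighborhood of $(Nx_0,Ny_0)$. Suppose that $N^{-1}h_N(\lfloor Nx\rfloor,Ny)\to H(x,y)$ in probability for each $(x,y)$ near $(x_0,y_0)$, and that $H$ is differentiable at $(x_0,y_0)$ with gradient $\nabla\ell_u$. Then the beads seen from $(\lfloor Nx_0\rfloor,Ny_0)$ converge to $\PP_u$, in total variation on bounded sets.
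\end{cor}

An example is a uniform Poissonized Young tableau, that is, a uniform increasing filling of a possibly skew diagram by numbers in $[0,1]$. A cell of content $k$ and entry $y$ gives the bead $(k,Ny)$. The existence of $H$ for such tableaux is due to Sun \cite{Sun}.

Theorem \ref{thm:main} also turns the existence theorem of \cite{Bou} into a classification.

\begin{thm}\label{thm:class}
\textup{(i)} Let $\PP$ be a Gibbs measure, with no invariance assumed. If almost surely
\[
\liminf_{N\to\infty}\frac1N\sup_{\partial B_N}|h-h(0,0)-\ell_u|=0,
\]
then $\PP=\PP_u$.

\textup{(ii)} Every Gibbs measure that is invariant and ergodic under $\ZZ\times\RR$, and has beads, is one of the $\PP_u$. In particular, its density of beads is finite.
\end{thm}

Local convergence was known for special boundary conditions, through explicit kernels. These include the minors of GUE matrices \cite{ANvM,Him}, the bead analogue of the hexagon \cite{FFN}, one level of a Gelfand--Tsetlin pattern with a given top row \cite{Met}, and tableaux whose shape is a dilation of a fixed Young diagram \cite{BBFM}. As noted in \cite{Bou}, uniqueness can be approached through Sheffield's theory of random surfaces \cite{Shef}. That theory concerns shift-invariant measures of finite specific free energy, and we do not use it.

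The closest earlier result is Aggarwal's theorem \cite{Ag}, which is the analogue of Corollary \ref{cor:shape} for lozenge tilings and settles for them a conjecture of Cohn, Kenyon and Propp \cite{CKP}. Beads arise from lozenges as the slope degenerates, and we do not see how to deduce Theorem \ref{thm:main} from that result. We take from \cite{Ag} the idea of trapping the model between two systems of free nonintersecting walks that share its data on a line, except far away.

The rest of our argument is different, and involves no multiscale analysis. We use the comparison to show that, under local changes of the data on a cut, the partition function of half of the box varies like a Vandermonde determinant times an exponential. Horizontal cuts then force the limiting kernel to be either $J_{u'}$ with $|u'|=|u|$, or a kernel without beads. A vertical cut forces $\Re u'=\Re u$, and a continuity argument excludes the absence of beads. The link between Vandermonde conditional laws and integrable kernels is familiar, in the opposite direction, from the work of Bufetov \cite{Buf}.

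Section \ref{sec:paths} collects general facts on nonintersecting paths. The comparison is carried out in Sections \ref{sec:free} and \ref{sec:half}, and the results are proved in Sections \ref{sec:proof} and \ref{sec:class}. Throughout, $u$ is fixed and $\ell=\ell_u$. The letters $c,C$ denote positive constants that do not depend on $N$ or on the boundary data.

\section{Bead configurations and nonintersecting paths}\label{sec:paths}

\subsection{Monotonicity}

We prescribe the height on a \emph{pinned set} $\Pi$, made of the boundary of a rectangle and possibly of segments of the thread $0$. For data $\xi$ on $\Pi$, let $W(\xi)$ be the volume of the set of compatible positions of the remaining beads.

\begin{lem}\label{lem:mono}
We have $W(\xi)W(\xi')\le W(\xi\vee\xi')W(\xi\wedge\xi')$. If $\xi\le\xi'$, the uniform height function with data $\xi$ is stochastically smaller than the one with data $\xi'$.
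\end{lem}

\begin{proof}
We use the four functions theorem \cite{KR}. On a finite product of totally ordered $\sigma$-finite measure spaces, if nonnegative functions satisfy $f_1(x)f_2(y)\le f_3(x\vee y)f_4(x\wedge y)$, then $\int f_1\int f_2\le\int f_3\int f_4$.

For each maximal unpinned segment $(t_1,t_2)$ of a thread and each relevant integer $j$, take as a coordinate the first time at which $h\ge j$, truncated to $[t_1,t_2]$. Give it the measure $\delta_{t_1}+dt+\delta_{t_2}$. Then $W(\xi)$ is the integral of the indicator of compatibility with $\xi$. Maxima and minima of height functions are height functions, and they correspond to minima and maxima of the coordinates. This gives the first claim. For the second, multiply the indicators of $\xi$ and of $\xi\vee\xi'=\xi'$ by the indicator of an increasing event.
\end{proof}

\subsection{The Lindstr\"om--Gessel--Viennot formulas}

Let $0<A\le N$. From now on the box is pinned on $\partial B_N$ and on the \emph{slit} $\{(0,t):A\le|t|\le N\}$. We write $W=W(\xi)$ and assume that $W>0$.

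Cut the trajectories of the particles at the pinned beads. We obtain nonintersecting paths with prescribed starting points $\mathsf s_i$ and endpoints $\mathsf e_i$. The heights on $\Pi$ label the paths, so the way in which these points are matched is forced. For two pairs (site, time) $v=(a,s)$ and $v'=(b,t)$, let $p(v,v')$ be the volume of the single paths from $v$ to $v'$ that do not jump across $\Pi$, with $p=0$ if $s\ge t$. When $-A<s<t<A$ and $b\ge a$, it equals $(t-s)^{b-a}/(b-a)!$.

The matrix $\mathsf M=[p(\mathsf s_i,\mathsf e_j)]$ has determinant $W$ \cite{KM,GV}. Put
\[
G(v,v')=\sum_{i,j}p(v,\mathsf e_j)(\mathsf M^{-1})_{ji}\,p(\mathsf s_i,v'),\qquad K=G-p .
\]
By the Schur complement formula, $(-1)^mW\det[K(v_i,v'_j)]_{i,j\le m}$ is the determinant of $\mathsf M$ bordered by the rows $v_i$ and the columns $v'_j$. It is thus the signed volume of the nonintersecting families with the extra starting points $v_i$ and the extra endpoints $v'_j$. Gluing paths, we see that $\det[K(v_i,v_j)]$ is the probability that all the $v_i$ are occupied, and that the beads are determinantal with kernel
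\[
J((k,s),(l,t))=K((k+1,s),(l,t)).
\]
For times in $(-A,A)$ and sites away from the sides of the box, the equations satisfied by $p$ give
\begin{equation}\label{eq:ode}
\partial_sG((a,s),v')=-G((a+1,s),v'),\qquad \partial_tG(v,(b,t))=G(v,(b-1,t)).
\end{equation}

A \emph{cut} is either a \emph{line} $t=t_0$ with $|t_0|<A$, or the thread $0$. The data on a cut is a finite set $X$, of occupied sites in the first case and of bead times in the second. We write $h_X$ for its height function. Let $W_+(X)$ be the volume of the \emph{forward} half of the box, above the line or to the right of the thread, and let $W_-(X)$ be that of the other half. The law of $X$ is $W_+(X)W_-(X)/W$. We ignore the finitely many lines that meet a pinned bead, which is harmless since $G$ is continuous.

For a tuple $\mathbf a$ and a set $Y$, let $W_\pm(\mathbf a,Y)$ be $W_\pm(\mathbf a\cup Y)$ times the sign of the permutation that sorts $(\mathbf a,Y)$. It is $0$ if two entries coincide. Splitting the families with extra endpoints along the cut gives
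\begin{align}
\det[K((a_i,t_0),(b_j,t_0))]&=\frac1W\sum_YW_+(\mathbf a,Y)W_-(\mathbf b,Y),\label{eq:line}\\
J((0,s),(0,t))&=\frac1W\int W_+(s,Y)W_-(t,Y)\,dY.\label{eq:thread}
\end{align}
In \eqref{eq:thread}, only the points of $Y$ in $(-A,A)$ vary.

\section{Two bead models on a cylinder}\label{sec:free}

To each kind of cut we attach a Markov process moving in the forward direction, which we call the \emph{free process}. The one for lines appears in \cite{Gor,Joh}, and the one for threads in \cite{MOW}.

Let $M=4N$. Let $n$ be an even integer nearest to $M\arg u/\pi$ for a line, and to $M\Im u/\pi$ for a thread. A state is an increasing sequence $X=(x_j)$, in $\ZZ$ or in $\RR$ respectively, with $x_{j+n}=x_j+M$. Its labels fix the additive constant of its height function. Put
\[
\Delta(X)=\prod_{1\le i<j\le n}\sin\frac{\pi(x_j-x_i)}M=\mathrm{const}\cdot\det[e^{i\omega_mx_j}]_{m,j\le n},\qquad \omega_m=\frac{2\pi}M\Bigl(m-\frac{n+1}2\Bigr).
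\]
For $|\eta|\le1$, define
\[
\Phi_\eta(X)=\Delta(X)\,e^{\kappa_\eta(x_1+\dots+x_n)},\qquad
\kappa_\eta=\begin{cases}\log|u|+\eta&\text{for a line,}\\-\Re u-\eta&\text{for a thread.}\end{cases}
\]

\emph{Lines.} A particle jumps by $+1$, together with its translates, at rate $\Phi_\eta(X')/\Phi_\eta(X)$, where $X'$ is the new state. The determinant formula gives
\begin{equation}\label{eq:eigen}
\sum_{X'}\Delta(X')=\Delta(X)\sum_me^{i\omega_m}=\Delta(X)\,\frac{\sin(\pi n/M)}{\sin(\pi/M)} .
\end{equation}
So the jumps in one period form a Poisson process of rate $Me^\eta\Im u/\pi+O(1)$.

\emph{Threads.} Let $\mu=\Re u+\eta$. Integrating the columns of the determinant gives
\[
\int_{x_j<x'_j<x_{j+1}}\Phi_\eta(X')\,dX'=\lambda(\mu)\Phi_\eta(X),\qquad\lambda(\mu)=\frac{1+e^{-\mu M}}{\prod_m(\mu-i\omega_m)} .
\]
We give the next thread the density $\Phi_\eta(X')/(\lambda(\mu)\Phi_\eta(X))$ on this set. The displacement $\sum_{j=1}^n(x'_j-x_j)$ lies in $[0,M]$, and its Laplace transform $\lambda(\mu+\cdot)/\lambda(\mu)$ does not depend on $X$. Successive displacements are therefore i.i.d. By the product formula for $\cosh$, $\lambda(\mu)$ is proportional to $e^{-\mu M/2}\prod_\omega(1+\mu^2/\omega^2)$, where $\omega\in\frac{2\pi}M(\ZZ+\frac12)$ and $\omega>\pi n/M$. The mean displacement is thus
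\[
-(\log\lambda)'(\mu)=M\arg(u+\eta)/\pi+O(1).
\]

In both cases, the density of a trajectory with respect to volume is a constant times $\Phi_\eta(X_{\rm final})/\Phi_\eta(X_{\rm initial})$. In particular the process is uniform in a box, given the outside.

Let $d$ denote the distance to the cut. Put $\beta(\eta)=(e^\eta-1)\Im u/\pi$ for a line and $\beta(\eta)=(\arg u-\arg(u+\eta))/\pi$ for a thread. This number has the sign of $\eta$.

\begin{lem}\label{lem:free}
Let $F\ge N^{2/3}$. If the free process starts from a height at least $\ell-F$ on the period $[-2N,2N]$, then with probability $1-O(e^{-cN^{1/3}})$ its height is at least $\ell+\beta(\eta)d-CF$ on the forward half of $B_N$. The same holds for upper bounds.
\end{lem}

\begin{proof}
Both processes preserve the order of height functions under a suitable coupling. For lines, the rate of $x_j$ is a constant times
\[
\prod_{j<i<j+n}\Bigl(\cos\frac\pi M-\sin\frac\pi M\,\cot\frac{\pi(x_i-x_j)}M\Bigr),
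\]
which increases with the $x_i$. For threads, the transition density is log-supermodular in $(X,X')$ up to a function of $X$, because $\log\sin$ is concave. The four functions theorem then applies. It is therefore enough to prove the bounds, with $F=N^{2/3}$, for one convenient random initial state.

By the eigenvalue relations above and their mirror images, the law proportional to $\Delta^2$ on configurations modulo $M$ is stationary. It is rotation invariant and determinantal with a projection kernel of rank $n$. So the number of points in an arc is a sum of at most $n$ independent Bernoulli variables \cite{HKPV}. By Hoeffding's inequality, at each integer distance $d$ the height is within $CN^{2/3}$ of a function with the slope of $\ell$ along the cut, with the required probability.

The average of the height over a period changes by $1/M$ times the number of jumps, or by $-1/M$ times the total displacement. For $d\le2N$, these two quantities are within $N^{5/3}$ of their means with the required probability. The means were computed above. A union bound and monotonicity in time finish the proof.
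\end{proof}

\begin{lem}\label{lem:flat}
If $F\ge N^{2/3}$ and $|\xi-\ell|\le F$ on $\Pi$, then $|h-\ell|\le CF$ on $B_N$ with probability $1-O(e^{-cN^{1/3}})$.
\end{lem}

\begin{proof}
Run the free process for lines with $\eta=0$ from time $-N$, and add a suitable integer to its height. By Lemma \ref{lem:free}, it lies between $\ell+F$ and $\ell+CF$ on $B_N$ with the stated probability. On that event its data on $\Pi$ dominate $\xi$, and Lemma \ref{lem:mono} gives the upper bound. The lower bound is proved in the same way.
\end{proof}

\section{The partition function of half of the box}\label{sec:half}

Fix $L>0$, and let $N^{2/3}\le F=o(N)$. If the cut is a line, assume also that $F=o(A)$ and $|t_0|\le2A/3$. A \emph{move} replaces one point $x$ of $X$ by a point $x'$, with $|x|\le N/10$ and $|x-x'|\le L$. We call the result $X'$, and name the two sets so that $h_X\le h_{X'}$.

We say that $X$ is \emph{flat} if $|h_X-\ell|\le F$ on the cut. In that case $\hat X$ denotes a periodic extension of $X$ whose height is within $2F$ of $\ell$ on $[-2N,2N]$. We choose the added points to depend only on the heights at the ends of the cut. The \emph{outer data} of a half of the box are its pinned data off the cut, together with these two heights.

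\begin{prop}\label{prop:ratio}
The following estimates hold uniformly as $N\to\infty$.

\textup{(a)} Let $X$ be flat. If the outer data of the forward half are at most $\ell+F$, then
\[
W_+(X')\le(1+o(1))\,\frac{\Phi_0(\hat X')}{\Phi_0(\hat X)}\,W_+(X).
\]
If they are at least $\ell-F$, the reverse inequality holds.

\textup{(b)} Let the cut be a line, let $x'=x+1$, and let the outer data be within $F$ of $\ell$. The set $X$ need not be flat. If $h_X\ge\ell-F$ at the thread $x$, then $W_+(X')\le CN\,W_+(X)$. If $h_X\le\ell+F$ there, then $W_+(X)\le CN\,W_+(X')$.

The same statements hold for $W_-$, with $\kappa_0$ replaced by $-\kappa_0$.
\end{prop}

\begin{proof}
The statements on $W_-$ follow from those on $W_+$ by the symmetry $h(k,t)\mapsto-h(-k,-t)$.

Fix a small $\eta>0$, and let $\|y\|$ be the distance from $y$ to $M\ZZ$. Put
\[
\psi(y)=\max\bigl(\eta(\|y\|-N/2),\,-2F\bigr).
\]
Along the cut, replace the slope of $\ell$ by the exact slope of periodic states, which changes $\ell$ by $O(1)$ on a period. Let $\overline X$ be the periodic state whose height is $\max(h_X,\lfloor\ell+\psi\rfloor)$ on $[-N,N]$ and $\lfloor\ell+\psi\rfloor$ on the rest of the period. Under the first hypothesis of (a) or of (b), it agrees with $X$ at the place of the move. Let $\overline X'$ be the result of the same move.

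Run the free process with parameter $\eta$ from $\overline X$, and let $\zeta$ be its outer data. We claim that $\zeta\ge\xi$ with probability $1-o(1)$. By Lemma \ref{lem:free}, this holds at distances $d\ge C_\eta F$ from the cut. These cover the far side of the half box and, for a line, the slit. The other pinned points lie on the two lateral sides, at distance $o(N)$ from the ends of the cut. At these ends the initial height exceeds $\ell$ by $\eta N/2+O(1)$, so it suffices to see that the height changes by $o(N)$ within distance $o(N)$. For threads, it changes by at most $d$. For lines, the change is a nonnegative $1$-Lipschitz function of $k$. Its sum over a period is the number of jumps, which is $o(N^2)$ with probability $1-o(1)$, so its maximum is $o(N)$. This proves the claim.

Now display the outer data in the notation. Integrating the density of the free process over everything outside the half box gives
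\[
\Phi_\eta(\overline X)=\int W_+(\overline X,\zeta)\,\Psi(d\zeta),\qquad\Phi_\eta(\overline X')=\int W_+(\overline X',\zeta)\,\Psi(d\zeta),
\]
with the same positive measure $\Psi$. The law of $\zeta$ is $W_+(\overline X,\zeta)\Psi(d\zeta)/\Phi_\eta(\overline X)$. When $\zeta\ge\xi$, Lemma \ref{lem:mono} gives
\[
W_+(X',\xi)\,W_+(\overline X,\zeta)\le W_+(X,\xi)\,W_+(\overline X',\zeta).
\]
Integrating over these $\zeta$, we obtain
\begin{equation}\label{eq:upper}
W_+(X')\le(1+o(1))\,\frac{\Phi_\eta(\overline X')}{\Phi_\eta(\overline X)}\,W_+(X).
\end{equation}
Define $\underline X$ and $\underline X'$ in the same way, with a minimum and with $\ell-\psi$. Under the second hypothesis of (a) or of (b), the free process with parameter $-\eta$ started from $\underline X'$ gives
\begin{equation}\label{eq:lower}
W_+(X)\le(1+o(1))\,\frac{\Phi_{-\eta}(\underline X)}{\Phi_{-\eta}(\underline X')}\,W_+(X').
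\end{equation}
For a unit move on a line, both ratios are $O(N)$, by \eqref{eq:eigen} and its mirror image. This proves (b).

If $X$ is flat, then $\overline X$, $\underline X$ and $\hat X$ agree on $\|y\|\le N/4$, and their heights differ by $O(\eta N)$ elsewhere. The logarithm of the ratio of the $\Delta$'s is the sum, over the other points $y$ of a period, of
\[
\varphi(y)=\log\left|\frac{\sin(\pi(x'-y)/M)}{\sin(\pi(x-y)/M)}\right| .
\]
We have $|\varphi'|\le CL/N^2$ on $\|y\|\ge N/4$. Summation by parts shows that the three sums differ by $O(\eta L)$. So the ratios in \eqref{eq:upper} and \eqref{eq:lower} are within a factor $e^{O(\eta L)}$ of the ones required in (a). Let $N\to\infty$ and then $\eta\to0$.
\end{proof}

\section{The bead measures as universal local limits}\label{sec:proof}

To prove Theorem \ref{thm:main}, it suffices to treat a sequence of boundary conditions with $N\to\infty$ and $|\xi-\ell|\le E$, where $N^{2/3}\le E=o(N)$. We make two reductions.

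First, a dilation of time turns $u$ into $u/|u|$ and the box into a rectangle. This rectangle contains a centered square of comparable size, to whose boundary Lemma \ref{lem:flat} applies. So we may assume that $u=e^{i\theta}$. In particular $\kappa_0=0$ for lines and $\kappa_0=-\cos\theta$ for threads.

Second, we put $A=\sqrt{EN}$ and condition on the heights on the slit. By Lemma \ref{lem:flat} they are within $CE$ of $\ell$ with probability $1-o(1)$. After changing $E$ by a constant factor, we are in the setting of Section \ref{sec:paths}, with
\[
|\xi-\ell|\le E\ \text{ on }\Pi,\qquad E=o(A),\qquad A=o(N).
\]

Fix any sequence $t_N$ with $|t_N|\le A/2$. Until the end of Section \ref{sec:vertical}, times are measured from $t_N$. We write $K_t(a,b)=K((a,t),(b,t))$.

\subsection{The kernel on a line}

\begin{lem}\label{lem:sym}
For fixed $a,b$, and locally uniformly in $t$, we have on the line at time $t$
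\begin{equation}\label{eq:abs}
\sum_Y|W_+(a,Y)W_-(b,Y)|\le(1+o(1))\,W .
\end{equation}
Along a subsequence, $K_t(a,b)$ converges for all $a,b$, locally uniformly in $t$. The limit is a symmetric matrix, and the matrix $(a-b)K_t(a,b)$ has rank at most $2$ in the limit.
\end{lem}

\begin{proof}
Let $m\in\{1,2\}$ and $\mathbf a,\mathbf b\in[-L,L]^m$. Take $F=CE$, with $C$ twice the constant of Lemma \ref{lem:flat}. In \eqref{eq:line}, call $Y$ \emph{good} if all its completions by $m$ sites of $[-L,L]$ are flat.

Let $Y$ be bad, and put $X_1=\mathbf a\cup Y$ and $X_2=\mathbf b\cup Y$. Suppose that $h_{X_1}\ge\ell$ at the thread $0$, and let $X_0$ have height $h_{X_1}\wedge h_{X_2}$. Both $X_1$ and $X_2$ are reached from $X_0$ by a bounded number of unit moves satisfying the first hypothesis of Proposition \ref{prop:ratio}(b). Hence
\[
W_+(X_1)W_-(X_2)\le N^C\,W_+(X_0)W_-(X_0).
\]
If instead $h_{X_1}<\ell$ there, the second hypothesis gives the same bound with $h_{X_0}=h_{X_1}\vee h_{X_2}$. In both cases $h_{X_0}$ deviates from $\ell$ by more than $F-2$, and each $X_0$ comes from a bounded number of $Y$. By Lemma \ref{lem:flat}, the bad $Y$ contribute $o(W)$ in absolute value.

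If $Y$ is good, its completions are connected by a bounded number of moves. Proposition \ref{prop:ratio}(a) gives a number $q(Y)\ge0$, independent of $\mathbf a$ and $\mathbf b$, such that
\[
\frac{W_+(\mathbf a,Y)W_-(\mathbf b,Y)}W=(1+o(1))\,q(Y)V_Y(\mathbf a)V_Y(\mathbf b),\qquad
V_Y(\mathbf a)=\prod_{i<j}(a_j-a_i)\prod_iw_Y(a_i).
\]
Here $w_Y(a)=\prod_y\sin(\pi(y-a)/M)$, where $y$ runs over $Y$ and over the points that the periodic extension adds in $[-2N,2N)$. Taking $\mathbf a=\mathbf b$ shows that $\sum_Yq(Y)V_Y(\mathbf a)^2\le1+o(1)$. The Cauchy--Schwarz inequality now gives \eqref{eq:abs}, and also
\begin{equation}\label{eq:gram}
\det[K_t(a_i,b_j)]=\sum_{Y\text{ good}}q(Y)V_Y(\mathbf a)V_Y(\mathbf b)+o(1).
\end{equation}

By \eqref{eq:ode},
\begin{equation}\label{eq:lax}
\partial_tK_t(a,b)=K_t(a,b-1)-K_t(a+1,b).
\end{equation}
So the entries are bounded and equicontinuous, and they converge along a subsequence. The limit, still denoted by $K_t$, satisfies \eqref{eq:lax}. It is symmetric by \eqref{eq:gram} with $m=1$.

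Take four distinct sites, and write $a_{ij}=a_i-a_j$ and $K_{ij}=K_t(a_i,a_j)$. By \eqref{eq:gram} with $m=2$, there is a number $\Sigma$, the limit of $\sum_Yq(Y)\prod_{i\le4}w_Y(a_i)$, such that
\[
K_{13}K_{24}-K_{14}K_{23}=a_{12}a_{34}\Sigma,\qquad K_{12}K_{34}-K_{14}K_{23}=a_{13}a_{24}\Sigma .
\]
Since $a_{14}a_{23}=a_{13}a_{24}-a_{12}a_{34}$, it follows that
\[
a_{12}a_{34}K_{12}K_{34}-a_{13}a_{24}K_{13}K_{24}+a_{14}a_{23}K_{14}K_{23}=0 .
\]
All the Pfaffians of order $4$ of the antisymmetric matrix $(a-b)K_t(a,b)$ vanish, so its rank is at most $2$.
\end{proof}

\begin{lem}\label{lem:toeplitz}
The limit does not depend on $t$. There are real numbers $c_0,c_1$ and $\alpha\in(0,\pi)$ such that it equals
\[
T(a,b)=c_0\mathbf 1_{a=b}+\frac{c_1}{2\pi i}\int_{e^{-i\alpha}}^{e^{i\alpha}}z^{a-b-1}\,dz ,
\]
where the integral is along the arc of the unit circle through $1$.
\end{lem}

\begin{proof}
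The principal minors of $K_t$ and of $I-K_t$ are limits of probabilities. Since $K_t$ is symmetric, it is an operator on $\ell^2(\ZZ)$ with $0\le K_t\le I$. Let $(Sf)(a)=f(a+1)$. Equation \eqref{eq:lax} reads $\dot K_t=[K_t,S]$. As $\dot K_t$ is symmetric, $K_t$ commutes with $S+S^{-1}$, and hence so does $[K_t,S]$.

The matrix $D_t(a,b)=(a-b)K_t(a,b)$ satisfies $\dot D_t=[D_t,S]-[K_t,S]$. Since $D_t$ has rank at most $2$ for all $t$, both $\dot D_t$ and $[D_t,S]$ have rank at most $4$. So the bounded operator $[K_t,S]$ has finite rank, and its range is invariant under $S+S^{-1}$. That operator has no eigenvector in $\ell^2(\ZZ)$, so $[K_t,S]=0$.

Thus $K_t(a,b)=\tau(a-b)$, where $\tau$ is even, square summable and independent of $t$. Any three translates of the sequence $j\tau(j)$ are linearly dependent, so it obeys a linear recurrence of order at most $2$ with constant coefficients. It is odd and $o(|j|)$, so it is a multiple of $\sin\alpha j$.
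\end{proof}

\subsection{The kernel at two different times}

\begin{lem}\label{lem:two}
If $c_1\ne0$, then $c_0=0$ and $c_1=1$. Moreover, along the same subsequence and locally uniformly,
\[
G((a,s),(b,t))\longrightarrow\frac1{2\pi i}\int_{e^{-i\alpha}}^{e^{i\alpha}}z^{a-b-1}e^{z(t-s)}\,dz .
\]
\end{lem}

\begin{proof}
We first show that $G((a,s),(b,t))\to(e^{(t-s)S}T)(a,b)$. Let $v_0=(a_0,s_N)$, where $s_N\to s_0$. For $t>s_N$, put
\[
f(a,t)=K((a,t),v_0),\qquad g(b,t)=K(v_0,(b,t)).
\]
Then $\partial_tf(a,t)=-f(a+1,t)$ and $\partial_tg(b,t)=g(b-1,t)$. The initial values converge to $T(a,a_0)$ and $(T-I)(a_0,b)$. Let $f_\infty$ and $g_\infty$ be the bounded solutions with these limiting initial values at $s_0$. Neither initial value vanishes identically, because $c_1\ne0$. The evolutions are invertible, so the same is true at every time.

The $2\times2$ minor $K(v_0,v_0)K_t(a,b)-f(a,t)g(b,t)$ is a signed volume divided by $W$. The families that it counts are those counted by $K_t(a,b)$ that pass through $v_0$. So \eqref{eq:abs} gives $|f(a,t)g(b,t)|\le2+o(1)$. These products satisfy the linear system \eqref{eq:lax}, whose bounded solutions are determined by their initial values. Therefore $f(a,t)g(b,t)\to f_\infty(a,t)g_\infty(b,t)$, locally uniformly.

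Near any given time, we can choose $a_1,b_1$ such that $f_\infty(a_1,t)g_\infty(b_1,t)$ stays away from $0$. There, all the ratios $f(a,t)/f(a_1,t)$ converge uniformly. The ratio with $a=a_1+1$ is minus the logarithmic derivative of $f(a_1,\cdot)$. So convergence of $f$ at one time of this neighborhood implies uniform convergence on all of it. The same holds for $g$. Starting from $s_0$ and using compactness, we get $f\to f_\infty$ and $g\to g_\infty$. Since $v_0$ was arbitrary, $G$ converges as claimed.

It remains to find $c_0$ and $c_1$. For $j\in\ZZ$ and $t>0$, put
\[
I_\alpha(j,t)=\frac1{2\pi i}\int_{e^{-i\alpha}}^{e^{i\alpha}}z^{j-1}e^{-zt}\,dz ,
\]
so that $|I_\alpha(j,t)|\le e^{-t\cos\alpha}$. For $j\ge1$, put $R_\alpha(j,t)=t^jI_\alpha(j,t)/j!$. Integrating the derivative of $z^je^{-zt}$ gives
\[
jR_\alpha(j,t)-(j+1)R_\alpha(j+1,t)=\frac{t^j}{\pi\,j!}\,e^{-t\cos\alpha}\sin(j\alpha-t\sin\alpha).
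\]
Choose $t\in[j,j+\pi/\sin\alpha]$ so that the sine is $\pm1$. The right side is then at least $c\,e^{j(1-\cos\alpha)}/\sqrt j$ in absolute value. Hence $R_\alpha$ is unbounded, for every $\alpha\in(0,\pi)$.

Now take $v=(0,0)$ and $v'=(j,t)$. The product $K(v,v')K(v',v)$ is minus the covariance of two indicators, so it is bounded by $1$. In the limit, moving one integral to the complementary arc,
\begin{align*}
K(v',v)&=c_0\mathbf 1_{j\le0}\frac{(-t)^{|j|}}{|j|!}+c_1I_\alpha(j,t),\\
K(v,v')&=(c_0+c_1-1)\mathbf 1_{j\ge0}\frac{t^j}{j!}-c_1(-1)^jI_{\pi-\alpha}(-j,t).
\end{align*}
We have $|I_\alpha I_{\pi-\alpha}|\le1$. So $j\ge1$ shows that $(c_0+c_1-1)R_\alpha$ is bounded, and $j\le-1$ shows that $c_0R_{\pi-\alpha}$ is bounded. Therefore $c_0=0$ and $c_1=1$.
\end{proof}

\subsection{The kernel on a thread}\label{sec:vertical}

\begin{lem}\label{lem:angle}
If $c_1\ne0$, then $\alpha=\theta$.
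\end{lem}

\begin{proof}
The height is pinned on the slit and is monotone in time. So every configuration on the thread $0$ is flat with $F=CA=o(N)$. This is the purpose of the slit. Proposition \ref{prop:ratio}(a) therefore applies to every $Y$ in \eqref{eq:thread}. For bounded $s,t$ it gives
\[
\frac{W_+(s,Y)W_-(t,Y)}W=(1+o(1))\,q(Y)\,e^{(t-s)\cos\theta}\,w_Y(s)w_Y(t),\qquad q(Y)\ge0 .
\]
Write $J(s,t)=J((0,s),(0,t))$. By the Cauchy--Schwarz inequality,
\[
e^{(s-t)\cos\theta}J(s,t)-e^{(t-s)\cos\theta}J(t,s)=o(1)\,\bigl(J(s,s)+J(t,t)\bigr).
\]
On the other hand, Lemma \ref{lem:two} gives
\[
J(s,t)\longrightarrow e^{(t-s)\cos\alpha}\,\frac{\sin((t-s)\sin\alpha)}{\pi(t-s)} .
\]
Hence $\cos\alpha=\cos\theta$.
\end{proof}

\subsection{Convergence to the bead measure}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We return to the original time coordinate. Let $\varrho_N(t)=K_t(1,0)$ be the density of beads on the thread $0$, and let $\rho=\sin\theta/\pi$. For any sequence $t_N\in[-A/2,A/2]$, the lemmas above show that every subsequence has a further subsequence along which one of two things happens:
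\begin{itemize}
\item $c_1=0$, and $\varrho_N(t_N)\to0$;
\item the kernel $J$, centered at $t_N$, converges locally uniformly to $J_u$, and $\varrho_N(t_N)\to\rho$.
\end{itemize}
So the distance from $\varrho_N$ to $\{0,\rho\}$ tends to $0$ uniformly on $[-A/2,A/2]$. Since $\varrho_N$ is continuous, for large $N$ it is close to the same one of these two values on the whole interval. The number of beads in this interval is always $O(A)$, so Lemma \ref{lem:flat} gives
\[
\int_{-A/2}^{A/2}\varrho_N(t)\,dt=\mathbb E\bigl[h(0,A/2)-h(0,-A/2)\bigr]=\rho A+O(E).
\]
As $E=o(A)$, that value is $\rho$. Taking $t_N=0$, we conclude that $J\to J_u$ along the whole sequence.

By Hadamard's inequality, the Fredholm expansions of the Janossy densities in a bounded window converge. Scheff\'e's lemma gives convergence in total variation. This holds for every sequence of data on the slit that are within $CE$ of $\ell$, hence uniformly over such data, and we can remove the conditioning.
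\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shape}]
Let $\varepsilon$ be given by Theorem \ref{thm:main}. For a small fixed $s>0$, the function $H$ is within $\varepsilon s/4$ of its tangent plane on the square of radius $s$ around $(x_0,y_0)$. The functions $h_N$ are monotone in each variable. Convergence on a finite grid therefore shows that, with probability $1-o(1)$, the height is within $\varepsilon\lfloor sN\rfloor$ of that plane on the box of radius $\lfloor sN\rfloor$. Condition on the outside of this box and apply Theorem \ref{thm:main}.
\end{proof}

\section{Classification of the Gibbs measures}\label{sec:class}

\begin{proof}[Proof of Theorem \ref{thm:class}]
(i) Let $\mathcal E$ be a local event. The conditional probabilities $\PP_N^\xi(\mathcal E)$ form a bounded reverse martingale, so they converge almost surely. By Theorem \ref{thm:main}, they tend to $\PP_u(\mathcal E)$ along a random subsequence. Taking expectations gives $\PP(\mathcal E)=\PP_u(\mathcal E)$.

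(ii) Normalize $h(0,0)=0$. By stationarity and interlacing, every thread has infinitely many beads in both directions. The ergodic theorem gives limits
\[
\sigma=-\lim_{|k|\to\infty}\frac{h(k,0)}k,\qquad\rho=\lim_{|t|\to\infty}\frac{h(0,t)}t\in(0,\infty].
\]
Both are invariant under $\ZZ\times\RR$. For $\rho$ this follows from interlacing. For $\sigma$ it holds because $h(k,t)-h(k,0)$ is finite and has a law independent of $k$. So they are constants. Moreover $\sigma\in(0,1)$, because it is the probability that a site is occupied, and each site is alternately occupied and empty.

Suppose that $\rho<\infty$. By stationarity, $N^{-1}h(\lfloor Nx\rfloor,Ny)\to\rho y-\sigma x$ in probability. Monotonicity makes this uniform on the box. So (i) applies, with $\arg u=\pi\sigma$ and $\Im u=\pi\rho$.

It remains to exclude $\rho=\infty$. Fix a large $r$, and let $u=re^{i\pi\sigma}$. The same argument gives some $F=o(N)$ such that, with probability $1-o(1)$,
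\[
h\ge\ell-F\ \text{ on }B_N\cap\{t\ge0\},\qquad h\le\ell+F\ \text{ on }B_N\cap\{t\le1\}.
\]
Condition on the outside of $B_N$, take $A=N$, and consider the line at a time $t\in[0,1]$. Let $X=Y\cup\{0\}$ and $X'=Y\cup\{1\}$, where $0,1\notin Y$.

Going forward in time, the conditional intensity $\lambda_+(t)$ of beads on the thread $0$ equals $W_+(X')/W_+(X)$ in the state $X$. Going backward, the intensity $\lambda_-(t)$ equals $W_-(X)/W_-(X')$ in the state $X'$. Suppose that $X$ is flat, that both states have positive probability, and that the outer data obey the two bounds above. Proposition \ref{prop:ratio}(a) shows that the product of these two ratios is at least $(1-o(1))r^2$. So for large $N$ one of them is at least $r/2$.

The threads $\pm1$ confine the beads of the thread $0$ to disjoint intervals. Let $(t^-,t^+)$ be the one that contains $t$, if there is one. Given all the other beads, the bead of this interval is uniform in it. The line is then in a state $X$ or in the corresponding state $X'$, according to whether the bead comes after or before $t$. Consequently
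\[
\PP(\lambda_+(t)\ge r/2)+\PP(\lambda_-(t)\ge r/2)\ge c_*-o(1),\qquad
c_*=\mathbb E\,\frac{\min(t-t^-,\,t^+-t)}{t^+-t^-},
\]
where the fraction is $0$ if there is no such interval. By stationarity, $c_*$ is positive and does not depend on $t$. It does not depend on $r$ either.

Let $\nu$ be the number of beads in $\{0\}\times[0,1]$. The integral of $\lambda_\pm$, stopped at the $m$th bead, has expectation at most $m$. By Markov's inequality,
\[
\int_0^1\PP(\lambda_\pm(t)\ge r/2)\,dt\le\PP(\nu\ge m)+\frac{2m}r .
\]
Letting $N\to\infty$, we get $c_*\le2\PP(\nu\ge m)+4m/r$ for all $r$ and $m$. This is impossible, since $\nu$ is finite.
\end{proof}

\section{Comments on the hypotheses}

The error $o(N)$ in Theorem \ref{thm:main} is optimal. A boundary condition within $\varepsilon N$ of $\ell_u$, for a fixed $\varepsilon$, may follow another plane $\ell_{u'}$, and the limit is then $\PP_{u'}$. The range of slopes is also complete: by Theorem \ref{thm:class}(ii), no ergodic Gibbs measure with beads has a degenerate slope.

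Some hypothesis at infinity is needed in Theorem \ref{thm:class}(i). Put on the thread $k\ge1$ the eigenvalues of the $k\times k$ corner of an infinite GUE matrix, and leave the other threads empty. By Baryshnikov's theorem \cite{Bar}, this is a Gibbs measure, and it is not a mixture of the $\PP_u$.

Our proof uses compactness and gives no rate of convergence. It also leaves open whether invariance under a single nonzero translation forces a Gibbs measure with infinite threads to be a mixture of the $\PP_u$.

\begin{thebibliography}{99}\small
\bibitem{ANvM} M. Adler, E. Nordenstam and P. van Moerbeke, The Dyson Brownian minor process, \emph{Ann. Inst. Fourier} 64 (2014), 971--1009.
\bibitem{Ag} A. Aggarwal, Universality for lozenge tiling local statistics, \emph{Ann. of Math.} 198 (2023); arXiv:1907.09991.
\bibitem{Bar} Yu. Baryshnikov, GUEs and queues, \emph{Probab. Theory Related Fields} 119 (2001), 256--274.
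\bibitem{BBFM} J. Borga, C. Boutillier, V. F\'eray and P.-L. M\'eliot, A determinantal point process approach to scaling and local limits of random Young tableaux, arXiv:2307.11885.
\bibitem{Bou} C. Boutillier, The bead model and limit behaviors of dimer models, \emph{Ann. Probab.} 37 (2009), 107--142.
\bibitem{Buf} A. I. Bufetov, Conditional measures of determinantal point processes, \emph{Funct. Anal. Appl.} 54 (2020).
\bibitem{CKP} H. Cohn, R. Kenyon and J. Propp, A variational principle for domino tilings, \emph{J. Amer. Math. Soc.} 14 (2001), 297--346.
\bibitem{FFN} B. J. Fleming, P. J. Forrester and E. Nordenstam, A finitization of the bead process, arXiv:0902.0709.
\bibitem{GV} I. Gessel and G. Viennot, Binomial determinants, paths, and hook length formulae, \emph{Adv. Math.} 58 (1985), 300--321.
\bibitem{Gor} A. Gordenko, Limit shapes of large skew Young tableaux and a modification of the TASEP process, preprint (2020).
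\bibitem{Him} Z. Himwich, Rising GUE eigenvalue process from a fixed level, arXiv:2604.27619.
\bibitem{HKPV} J. B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag, Determinantal processes and independence, \emph{Probab. Surv.} 3 (2006), 206--229.
\bibitem{Joh} S. G. G. Johnston, Continuous Kasteleyn theory for the bead model, arXiv:2207.13538.
\bibitem{KM} S. Karlin and J. McGregor, Coincidence probabilities, \emph{Pacific J. Math.} 9 (1959), 1141--1164.
\bibitem{KR} S. Karlin and Y. Rinott, Classes of orderings of measures and related correlation inequalities I, \emph{J. Multivariate Anal.} 10 (1980), 467--498.
\bibitem{Met} A. Metcalfe, Universality properties of Gelfand--Tsetlin patterns, arXiv:1105.1272.
\bibitem{MOW} A. Metcalfe, N. O'Connell and J. Warren, Interlaced processes on the circle, arXiv:0804.3142.
\bibitem{Shef} S. Sheffield, Random surfaces, \emph{Ast\'erisque} 304 (2005).
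\bibitem{Sun} W. Sun, Dimer model, bead model and standard Young tableaux: finite cases and limit shapes, arXiv:1804.03414.
\end{thebibliography}

\end{document}
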